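\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\past}{\R^3\times(-\infty,0)}

\title{Liouville theorems for the Navier-Stokes equations without decay of the axial velocity, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider three-dimensional Navier-Stokes flows in which two velocity components obey a scale-invariant bound of arbitrary size, and show that the third component inherits such a bound. As a consequence, a bounded ancient axi-symmetric mild solution with $|u_r|+|u_\theta|\le C/r$ is constant, and an axi-symmetric suitable weak solution with $|u_r|\le C/r$ is regular. This removes the assumption on the axial velocity from two theorems of Koch, Nadirashvili, Seregin and \v Sver\'ak. Without symmetry, we obtain regularity when two components belong to $L^\infty_tL^3_x$. The unconditional Liouville conjecture remains open.
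\end{abstract}

\section{Introduction}\label{intro}

Magnifying a solution near a possible singularity turns a question of regularity into a question about global solutions. Which equation these global solutions satisfy depends on how one magnifies. For the Navier-Stokes equations
\begin{equation}\label{nse}
u_t+u\cdot\nabla u+\nabla p-\Delta u=0,\qquad \div u=0,
\end{equation}
the usual choice is the symmetry $u\to\lambda u(\lambda x,\lambda^2t)$. It leads to bounded solutions of \eqref{nse} in $\past$, called {\it ancient}. Koch, Nadirashvili, Seregin and \v Sver\'ak \cite{KNSS} conjectured that bounded ancient mild solutions are constant. For axi-symmetric solutions with swirl they proved this under the assumption
\begin{equation}\label{knss}
|u(x,t)|\le \frac Cr,\qquad r=\sqrt{x_1^2+x_2^2},
\end{equation}
and they deduced that \eqref{knss} rules out axi-symmetric singularities. The second result was also obtained in \cite{CSTY}.

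The quantity $ru_\theta$ satisfies a maximum principle, so \eqref{knss} is essentially a condition on $u_r$ and $u_z$. It has since been relaxed in several ways. Lei and Zhang \cite{LZ} assume that the stream function is in $BMO$, Seregin \cite{Ser20} assumes that one of the scaled local energies is bounded, and Pan \cite{Pan16} allows a small power of $\log\log(1/r)$ in \eqref{knss}. Each of these conditions restricts the axial velocity. Vortex stretching, on the other hand, is governed by $u_r/r$, and this suggests the following question:

\smallskip\noindent
{\sl Is it enough to assume \eqref{knss} for the components perpendicular to the axis?}
\smallskip

Regularity is known when $ru_r\ge-C$ with $C<2$, see \cite{Pan17,ZZ}. The threshold comes from the term $\frac2r\partial_r$ in the equation for $ru_\theta$. Arbitrary constants were recently reached by Q.~S.~Zhang \cite{QZ} for the different condition $u_r\ge-C/\sqrt{T-t}$, which does not allow $u_r\sim-1/r$ close to the axis. Other results ask for more than boundedness of $ru_\theta$. For Liouville theorems one can assume decay at infinity \cite{LZZ} or periodicity in $z$ \cite{LRZ}. For regularity one can assume logarithmic decay at the axis, see \cite{Pal,YZ} and the references there.

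We answer the question affirmatively, for every value of $C$. We prove that a bounded ancient axi-symmetric weak solution with $|u_r|+|u_\theta|\le C/r$ has the form $(0,0,b(t))$ (Theorem~\ref{liouville}). We also prove that an axi-symmetric suitable weak solution is regular if $|u_r|\le C/r$, or more generally if $u_r$ stays bounded in the Morrey norm
\begin{equation}\label{morrey}
\|g\|_M=\sup_{x,\,\rho}\ \rho^{-2}\int_{B_\rho(x)}|g|
\end{equation}
(Theorem~\ref{radial}). This is the weakest norm which is invariant under translations and the Navier-Stokes scaling and controls $L^1(B_1)$. It is finite for $1/r$ and for functions in weak $L^3$.

The main step does not use symmetry. If two components are bounded in the norm \eqref{morrey} up to a first singular time, then the scaled kinetic energy of the whole velocity is bounded (Theorem~\ref{typeone}). One consequence is that the $L^\infty_tL^3_x$ criterion of Escauriaza, Seregin and \v Sver\'ak \cite{ESS} needs only two components (Theorem~\ref{ess}). The non-endpoint two-component criteria are in \cite{BC,BW}. To our knowledge, the endpoint was available only with smallness or with an additional condition on the third component, as in \cite{WZ}.

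The idea of the proofs is as follows. Write $u=(v,w)$, with $v$ horizontal. If at some scale $w$ is $K$ times larger than $v$, incompressibility makes the flow $K$ times longer than it is wide. We therefore divide both $w$ and $x_3$ by $K$. As $K\to\infty$ the pressure drops out, and $w$ solves a scalar equation of boundary layer type. This equation has no diffusion in $x_3$, but the bound on $v$ supplies enough regularity in that direction to run De Giorgi's iteration. The resulting Liouville theorem shows that $K$ cannot be large. Using cylinders whose shape depends on the size of the solution is DiBenedetto's intrinsic scaling \cite{DiB}. Blow-up arguments under anisotropic bounds appear, for a different problem, in \cite{CIV}.

We do not prove the conjecture of \cite{KNSS}, even for axi-symmetric solutions with bounded $ru_\theta$. The one-sided condition $u_r\ge-C/r$ with large $C$ also stays open. It allows the re-scaled radial velocity to concentrate on horizontal planes, and the regularity in $x_3$ is then lost.

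\section{Preliminaries}\label{prelim}

We write $x=(x',z)$, $r=|x'|$ and $u=(v,w)$ with $v\in\R^2$. The operators $\nabla'$ and $\Delta'$ act in $x'$, and $D_\rho$ denotes a disc in $\R^2$. A number $A\ge1$ is fixed throughout, and the constants $C,c>0$ may depend on it. We will often use the following inequality of Meyers and Ziemer \cite{MZ}.

\begin{Lemma}\label{trace}
Let $\mu\ge0$ be a measure on $\R^n$, $n=2,3$, such that every ball of radius $\rho$ has measure at most $A\rho^{n-1}$. Then $\int|g|\,d\mu\le C\int|\nabla g|\,dx$ for every compactly supported Lipschitz function $g$.
\end{Lemma}

Fix a radial mollifier $\eta\ge0$ supported in $B_1\subset\R^3$ and let $\eta'(x')=\int\eta\,dz$. A subscript $\rho$ on a kernel denotes the dilation which preserves its integral. Let $S_\rho$ be convolution with $\eta_\rho$, and let $S'_\rho$ be convolution in $x'$ with $\eta'_\rho$. We measure oscillation at the scale $\rho$ in a weak sense:
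$$
\osc_\rho g=\sup\Big\{\|\vf_\rho*g\|_\infty:\ \vf\in C_c^\infty(B_1),\ \int\vf=0,\ |\nabla\vf|\le1\Big\}.
$$
Directly from the definition,
\begin{equation}\label{dyadic}
|S_\rho g-S_{\rho'}g|+\rho|\nabla S_\rho g|\le C\osc_\rho g\qquad(\rho/2\le\rho'\le\rho).
\end{equation}
If $\div u=0$ and $\|v\|_M\le A$, then, for $\vf$ as above and also for $\vf=\eta$,
\begin{equation}\label{slow}
|\vf_\rho*v|\le C\rho^{-1},\qquad |\partial_z(\vf_\rho*w)|\le C\rho^{-2}.
\end{equation}
Let $\mathcal M$ be the maximal operator over balls of radius at most one.

\begin{Lemma}\label{hedberg}
Let $u$ be smooth and divergence-free. Assume that, for some $K\ge A$,
\begin{equation}\label{hyp}
\|v\|_M\le A,\qquad \osc_\rho w\le K\max(1,1/\rho)\quad\text{for all }\rho>0.
\end{equation}
Then $|u-S_1u|^2\le CK\mathcal M|\nabla u|$ and
$$
|S_1w(x)-S_1w(y)|\le CK\log\big(2+|x'-y'|+|x_3-y_3|/K\big).
$$
\end{Lemma}

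\begin{proof}
For the first bound we use Hedberg's argument. Put $m=\mathcal M|\nabla u|(x)$. For $\rho\le1$ we have $|u-S_\rho u|\le C\rho m$, and $|S_\rho u-S_1u|\le CK/\rho$ by \eqref{dyadic}. If $m\le K$, use the first inequality with $\rho=1$. Otherwise use both with $\rho=(K/m)^{1/2}$.

For the second bound let $R$ be the argument of the logarithm. By \eqref{dyadic} and \eqref{slow} we have $|S_1w-S_Rw|\le CK\log R$, $|\nabla'S_Rw|\le CK/R$ and $|\partial_zS_Rw|\le C/R^2$. These give the claim.
\end{proof}

\section{Solutions of the limit problem}\label{limit}

The system which will arise in the limit is
\begin{equation}\label{slender}
w_t+\nabla'\cdot(vw)+\partial_z(w^2)=\Delta'w,\qquad \nabla'\cdot v+\partial_zw=0 .
\end{equation}
By a {\it slender flow} we mean a distributional solution of \eqref{slender} in $\past$ with the following two properties. First, $w\in L^4$ and $\nabla'w\in L^2$ on bounded sets. Second, $v(\cdot,z,t)$ is a measurable family of $\R^2$-valued measures on $\R^2$ with
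\begin{equation}\label{slice}
|v(\cdot,z,t)|(D_\rho(x'))\le A\rho\quad\text{for all discs and a.e. }(z,t).
\end{equation}
By Lemma~\ref{trace} with $n=2$, the map $g\mapsto gv$ extends continuously to functions with $g,\nabla'g\in L^1_{\rm loc}$. This defines the product $vw$. The second equation and \eqref{slice} give
\begin{equation}\label{lip}
|\partial_zS'_\rho w|\le C\rho^{-2}.
\end{equation}
The class of slender flows with a given $A$ is invariant under spatial translations, under the reflection $w\to-w(x',-z,t)$, and under
\begin{equation}\label{sym}
w\to w(x',z+bt,t)-b,\qquad w\to\sigma^{-1}w(Rx',\sigma R^2z,R^2t).
\end{equation}
In each case $v$ undergoes the same change of variables, and in the last case it is also multiplied by $R$.

Let $P_s=D_s\times(-s,s)$ and $Q_s=P_s\times(-s,0)$. For a closed interval $I\subset[-2,2]$ let $G_I(a)$ be $a$ minus the point of $I$ nearest to $a$. With $g=G_I(w)$, so that $|g|=\dist(w,I)$, we set
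$$
Y(I,s)=\esssup_{-s<t<0}\int_{P_s}g^2\,dx+\int_{Q_s}|\nabla'g|^2\,dx\,dt .
$$

\begin{Lemma}\label{cacc}
For a slender flow and $0<s<s'\le1$,
$$
Y(I,s)\le \frac C{(s'-s)^2}\int_{Q_{s'}}(g^2+|g|^3).
$$
\end{Lemma}

\begin{proof}
We use a commutator argument of DiPerna-Lions type. Let a bar denote $S'_\rho$. The field $(\bar v,\bar w)$ is divergence-free, $\bar v$ is bounded and satisfies \eqref{slice}, and
\begin{equation}\label{moll}
\bar w_t+\bar v\cdot\nabla'\bar w+\bar w\,\partial_z\bar w-\Delta'\bar w=-\nabla'\cdot\tau-\partial_z\kappa,
\end{equation}
where $\tau=\overline{vw}-\bar v\bar w$ and $\kappa=\overline{w^2}-\bar w^2$. Lemma~\ref{trace} and Poincar\'e's inequality give
$$
|\tau|\le C\fint_{D_\rho(x')}|\nabla'w|,\qquad 0\le\kappa\le C\rho^2\fint_{D_\rho(x')}|\nabla'w|^2 .
$$
The limits below are taken as $\rho\to0$, on bounded sets.

The field $\tau$ tends to zero in distributions. This is clear for smooth $w$, and follows in general by approximation and Lemma~\ref{trace}. As $\tau$ is bounded in $L^2$, it tends to zero weakly in $L^2$. Also $\kappa\to0$ in $L^2$, because $w\in L^4$. Finally, $\rho^{-2}\kappa$ is uniformly integrable, while $\rho^2\partial_z\bar w=-\rho^2\nabla'\cdot\bar v$ is bounded and is $O(\rho)$ in $L^1$. Hence $\kappa\,\partial_z\bar w\to0$ in $L^1$.

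Let $\chi$ be a standard parabolic cut-off between $Q_s$ and $Q_{s'}$, and let $g_*=G_I(\bar w)$. Locally $\bar w\in L^2_tH^1_x$ by \eqref{lip}, and $\bar w_t\in L^2_tH^{-1}_x$. We may therefore test \eqref{moll} with $g_*\chi^2$ up to any time. Since $g_*\to g$ and $\nabla'g_*\to\nabla'g$ strongly in $L^2$, the contribution of the right-hand side tends to zero. The convective terms give
$$
-\frac12\int g_*^2\,(\bar v\cdot\nabla'+\bar w\,\partial_z)\chi^2 .
$$
Here $|\bar w|\le2+|g_*|$, and by Lemma~\ref{trace}
$$
\int|\bar v|\,g_*^2|\nabla'\chi^2|\le C\int|\nabla'(g_*^2\nabla'\chi^2)|
\le\frac12\int|\nabla'g_*|^2\chi^2+\frac C{(s'-s)^2}\int_{Q_{s'}}g_*^2 .
$$
The other terms are those of the heat equation. Letting $\rho\to0$ proves the lemma.
\end{proof}

In the next lemma, \eqref{lip} takes the place of the missing diffusion in $z$.

\begin{Lemma}\label{dg}
There is $\ve_0=\ve_0(A)>0$ with the following property. If $I\subset[-1,1]$, $0<\delta\le1$, and a slender flow satisfies
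$$
\esssup_{-1<t<0}\int_{P_1}\dist(w,I)^2\le\ve_0\delta^{21},
$$
then $\dist(w,I)\le\delta$ in $Q_{1/2}$.
\end{Lemma}

\begin{proof}
{\it Step 1: an embedding inequality.} In this step $I\subset[-2,2]$ is arbitrary. Let $\frac12\le s<s'\le1$, $d=s'-s$, and $E=\esssup_{-s'<t<0}\int_{P_{s'}}g^2$. We claim that, if $\lambda>0$ and $E\le c\min(\lambda^3d^4,\lambda d^2)$, then
\begin{equation}\label{embed}
\int_{Q_s\cap\{|g|>\lambda\}}|g|^{7/2}\le C(1+\lambda^{-2})E^{1/2}\int_{Q_{s'}}|\nabla'g|^2 .
\end{equation}
We may assume $E>0$. Take a point $(x,t)\in Q_s$, outside a null set, at which $a=|g|>\lambda$. By symmetry let $g(x,t)=a$. Put $\rho=(C_1E/a^3)^{1/4}$, with $C_1$ to be fixed. For $c$ small we have $\rho\le d$ and $a\rho^2\le d$.

Suppose that $\dist(S'_\rho w(x,t),I)>a/4$. By \eqref{lip} this distance exceeds $a/8$ on a vertical segment in $P_{s'}$ of length $c_1a\rho^2$. Jensen's inequality then gives $E\ge c_2a^3\rho^4=c_2C_1E$. We fix $C_1$ so that this is impossible. Thus, with $k=\max I$,
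$$
S'_\rho w(x,t)-k\le a/4 .
$$
On the other hand, everywhere
$$
w-k\ge a-(1+4/a)|g-a| .
$$
Indeed, $w-k=g$ where $g>0$, and elsewhere $w-k\ge g-4$ and $|g-a|\ge a$. Let $m$ be the horizontal maximal function of $|\nabla'g|1_{Q_{s'}}$ at $(x,t)$. Then $S'_\rho|g-a|(x,t)\le C\rho m$. Averaging the last display, we obtain $a\le C(1+1/\lambda)\rho m$, that is,
$$
a^{7/4}\le C(1+1/\lambda)E^{1/4}m .
$$
Squaring and using the maximal theorem gives \eqref{embed}.

{\it Step 2: smallness of the energy.} Inequality \eqref{embed} with $\lambda=d^{-2}$ gives $\int_{Q_s}|g|^{7/2}\le Cd^{-7}+CY(I,s')$. We combine this with Lemma~\ref{cacc} through an intermediate cylinder. Since $3<7/2$, Young's inequality yields
$$
Y(I,s)\le\tfrac12Y(I,s')+C(s'-s)^{-14}.
$$
As $Y(I,1)<\infty$, the usual iteration over $s$ shows that $Y(I,0.9)\le C$, and so $\int_{Q_{0.8}}|g|^{7/2}\le C$. Interpolation with the hypothesis gives $\int_{Q_{0.8}}|g|^3\le C\ve_0^{1/3}\delta^7$. By Lemma~\ref{cacc}, $Y(I,3/4)\le \ve_1\delta^7$ with $\ve_1=C\ve_0^{1/3}$.

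{\it Step 3: iteration.} Let $I_j=I+(1-2^{-j})[-\delta,\delta]$, $g_j=G_{I_j}(w)$, $\lambda_j=2^{-j-1}\delta$, and $Y_j=Y(I_j,\frac12+2^{-j-2})$. Then
$$
g_{j+1}^2+|g_{j+1}|^3\le2\lambda_j^{-3/2}|g_j|^{7/2}1_{\{|g_j|>\lambda_j\}} .
$$
By Lemma~\ref{cacc} and \eqref{embed},
$$
Y_{j+1}\le C2^{6j}\delta^{-7/2}Y_j^{3/2}\qquad\text{as long as }Y_j\le c\,2^{-7j}\delta^3 .
$$
For small $\ve_1$, induction gives $Y_j\le\ve_12^{-12j}\delta^7$. Hence $Y_j\to0$, as required.
\end{proof}

When $v$ is singular only along a line, we can also reduce the oscillation.

\begin{Lemma}\label{holder}
There are $\theta,\delta\in(0,\frac12)$, depending only on $A$, with the following property. If a slender flow satisfies $|v|\le A/r$, and $|w|\le1$ in $Q_1$, then either $w\ge-1+\delta$ in $Q_\theta$ or $w\le1-\delta$ in $Q_\theta$.
\end{Lemma}

\begin{proof}
Fix a smooth $\alpha(x')\ge0$ with integral one, supported in $\{\frac14<r<\frac12\}$. The mean $m(z,t)=\int w\alpha\,dx'$ satisfies $|\partial_zm|\le C$. Choose $s\in(0,\frac14)$ so that $|m(z,t)-m(0,t)|\le\frac12$ for $|z|\le2s$. After a reflection, we may assume that $m(0,t)\ge0$ on a subset of $(-s,-3s/4)$ of positive measure.

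Consider the slender flow $F=1+w(x',z-t,t)$, whose horizontal part we again call $v$. In $D_1\times(-s,s)\times(-s,0)$ we have $0\le F\le2$. At the times just selected, $\int F\alpha\,dx'\ge\frac12$ for $|z|<s$.

Away from the axis $v$ is locally bounded. There the relation $\partial_zF=-\nabla'\cdot v$ implies, by mollification, that $\partial_z(F^2)=2v\cdot\nabla'F-2\nabla'\cdot(vF)$. Therefore
\begin{equation}\label{onslice}
F_t-\nabla'\cdot(vF)+2v\cdot\nabla'F=\Delta'F\qquad(r>0).
\end{equation}
No $z$-derivative occurs here. So for almost every $z$, \eqref{onslice} is a linear uniformly parabolic equation in $(x',t)$. Its non-negative solutions satisfy the parabolic Harnack inequality, with a constant depending only on the geometry and on $\sup|v|$, see \cite{AS}. We conclude that $F\ge c$ for $\frac14<r<\frac12$ and $t>-2s/3$.

The bound $|v|\le A/r$ is scale-invariant. We can therefore pass from $\{2^{-j-1}<r<2^{-j}\}$ to the next annulus with a time lag $4^{-j-1}s$ and the loss of a fixed factor. This gives $\gamma=\gamma(A)>0$ such that
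$$
F\ge c\,r^\gamma\quad\text{in }Q_{s/2}.
$$

It remains to cross the axis. Let $I=[2\delta,2]$, and let $Y$ refer to $F$. In $Q_{s/2}$ the function $g=G_I(F)$ satisfies $|g|\le1$ and vanishes for $r>\rho=(2\delta/c)^{1/\gamma}$. If $\rho<s/4$, Lemma~\ref{cacc} and Poincar\'e's inequality in $D_\rho$ give
$$
Y(I,s_1)\le\frac{C\rho^2}{(s_2-s_1)^2}\,Y(I,s_2)\qquad(s/4\le s_1<s_2\le s/2).
$$
Lemma~\ref{cacc} also gives $Y(I,s/2)\le C$. Hence $Y(I,s/4)\le C_N\rho^{2N}$ for every $N$, and in particular $Y(I,s/4)\le C\delta^{22}$.

For small $\delta$ we can now apply Lemma~\ref{dg} to $\frac12F(Rx',2R^2z,R^2t)$ with $R=s/4$, using the interval $[\delta,1]$ and $\delta/2$ in place of $\delta$. It shows that $F\ge\delta$ near the origin.
\end{proof}

\begin{Proposition}\label{rigid}
Suppose that a slender flow satisfies one of the following conditions, with a fixed $B$, for all $R\ge1$, all $z_0$ and almost all $t$:
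\begin{enumerate}
\item[\rm(i)] $\displaystyle\fint_{D_R\times\{|z-z_0|<R\}}w^2\le BR^{-2}$;
\item[\rm(ii)] $|v|\le A/r$ and $\displaystyle\inf_{b\in\R}\fint_{D_R\times\{|z-z_0|<R^2\}}|w-b|^2\le B$.
\end{enumerate}
Then $w$ is constant.
\end{Proposition}

\begin{proof}
Here $C$ may depend on the flow. Let
$$
Q(R,\sigma,b)=\{r<R,\ |z-bt|<\sigma R^2,\ -R^2<t<0\}.
$$
By \eqref{sym} and Lemma~\ref{dg} with $I=\{0\}$ and $\delta=1$,
\begin{equation}\label{bdd}
\esssup_{-R^2<t<0}\fint_{D_R\times\{|z|<\sigma R^2\}}w^2\le c\,\sigma^2
\quad\Longrightarrow\quad |w|\le\sigma\ \text{ in }Q(R/2,\sigma,0).
\end{equation}
In case (i) take $\sigma=N/R$ with a fixed large integer $N$. Letting $R\to\infty$ gives $w=0$.

In case (ii) let $\Phi=R^{-4}\alpha(x'/R)\psi(z/R^2)$, where $\alpha$ is as in the previous proof and $\psi\in C_c^\infty(-1,1)$ has integral one. Put $m_R(t)=\int w\Phi$. The two equations \eqref{slender} give
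$$
m_R'=\int(w-m_R)\big(v\cdot\nabla'\Phi+w\,\partial_z\Phi+\Delta'\Phi\big),
$$
so $|m_R'|\le CR^{-2}(1+|m_R|)$. By (ii), $|m_R-m_{R'}|\le C$ for $R\le R'\le2R$, and hence $|m_R(0)|\le C\log R$ for $R\ge2$. Gronwall's inequality extends this bound to $-R^2<t<0$. For these times the mean of $w^2$ over $D_R\times\{|z|<R^2\}$ is therefore at most $C\log^2R$.

Take $\sigma=\log^3R$ and use the last statement with $R\sqrt\sigma$ in place of $R$. The mean in \eqref{bdd} is at most $C\sigma\log^2R$. So for large $R$ we have $|w|\le\sigma$ in $Q(R/2,\sigma,0)$.

Let $\lambda=1-\delta/2$, with $\theta,\delta$ from Lemma~\ref{holder}. Repeated use of that lemma and \eqref{sym} produces numbers $|b_j|\le\sigma$ such that
$$
|w-b_j|\le\lambda^j\sigma\quad\text{in }Q(\theta^jR/2,\lambda^j\sigma,b_j).
$$
Choose $j$ with $\theta^j$ comparable to $R^{-1/2}$ and let $R\to\infty$. Then $\lambda^j\sigma\to0$. Since $\lambda>\theta$, the radius and the length of the cylinder are at least $cR^{1/2}$, while $|b_j|\le\log^3R$. The cylinders thus exhaust $\past$, and $w$ is constant.
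\end{proof}

\section{Solutions of Navier-Stokes with a large third component}\label{large}

In order to localize later, we allow a force $f\in L^1_tL^\infty_x$. In this section a {\it solution} is a field $u$ which is bounded, together with all its spatial derivatives, on compact time intervals, and which satisfies in $\R^3$
\begin{equation}\label{forced}
u_t+u\cdot\nabla u+\nabla p-\Delta u=f,\quad\div u=0,\quad\nabla p=\nabla R_iR_j(u_iu_j).
\end{equation}
Here $R_i$ are the Riesz transforms. The kernel of $\nabla R_iR_j$ is $O(|x|^{-4})$, so the last expression makes sense for bounded $u$. Since $\div u=0$, it does not change when a constant is added to $u$.

Our first goal is an energy estimate on cylinders of length $K$. It is known that a bound in $\dot B^{-1}_{\infty,\infty}$ controls the scaled energies \cite{SZ}. What matters here is the exact dependence on $K$.

\begin{Lemma}\label{energy}
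Let $u$ be a solution on $[-2,0]$ which satisfies \eqref{hyp} at each time, with $K\ge A$ and $\|f\|_{L^1L^\infty}\le1$. Let $\xi(t)=(\xi',h(t))$ be a point moving vertically, with $|S_1w(\xi(t),t)-\dot h(t)|\le LK$ for some $L\ge1$. Put $\Pi(t)=\xi(t)+D_1\times(-K,K)$. Then
$$
\sup_{-1\le t\le0}\fint_{\Pi(t)}|u-S_1u|^2+\int_{-1}^0\fint_{\Pi(t)}\Big(|\nabla u|^2+\frac{|u-S_1u|^4}{K^2}\Big)\le CL^2K^2 .
$$
\end{Lemma}

\begin{proof}
Let a bar denote $S_1$. Put
$$
U(x,y)=u(y)-\bar u(x),\qquad \langle F\rangle(x)=\int\eta(x-y)F(x,y)\,dy,\qquad e=\tfrac12\langle|U|^2\rangle .
$$
We subtract the energy identity of $\bar u$ from the mollified energy identity of $u$. The result is the balance of small-scale energy familiar from turbulence modelling \cite{Ger}:
\begin{equation}\label{germano}
e_t+\div(e\bar u+J)-\Delta e+\overline{|\nabla u|^2}
=|\nabla\bar u|^2-\langle U_iU_j\rangle\partial_j\bar u_i+\langle f(y)\cdot U\rangle,
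\end{equation}
where $J=\langle(\frac12|U|^2+p(y)-\bar p(x))U\rangle$.

We estimate the terms pointwise. Let $k(x)=(1+|x|^2)^{-2}$ and
$$
d=\big(K^2+k*|\nabla u|^2\big)^{1/2}.
$$
By Lemma~\ref{hedberg}, $|U|^2\le CK\mathcal M|\nabla u|(y)+CK^2\log^2(2+|x-y|)$. The maximal theorem on unit balls then gives
\begin{equation}\label{U}
\|U(x,\cdot)\|_{L^4(B_3(x))}^2+\int k(x-y)|U|^2\,dy\le CKd(x).
\end{equation}

Fix $x$, and a cut-off $\chi$ which equals one on $B_2(x)$ and is supported in $B_3(x)$. In $B_1(x)$ the pressure is the sum of $q=R_iR_j(\chi U_iU_j)$ and a function whose gradient is at most $CKd(x)$, by \eqref{U}. The Calder\'on-Zygmund inequality gives $\|q\|_2\le CKd$ and $\|\nabla q\|_{4/3}\le CK^{1/2}d^{3/2}$. Hence
\begin{equation}\label{p}
\|p-\bar p(x)\|_{L^2(B_1(x))}\le CKd,\qquad\|\nabla p\|_{L^1(B_1(x))}\le CK^{1/2}d^{3/2}.
\end{equation}
The horizontal part $U'$ of $U$ costs only a constant. Indeed, by Lemma~\ref{trace} and $|\bar v|\le C$,
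\begin{equation}\label{V}
\langle|U'||F|\rangle\le C\int_{B_1(x)}(|F|+|\nabla_yF|)\,dy .
\end{equation}
From \eqref{U}--\eqref{V} and $d\ge K$ we obtain, writing $J=(J',J_3)$,
$$
e\le CKd,\qquad |J'|+K^{-1}|J_3|\le CK^{1/2}d^{3/2}.
$$
For $(i,j)\ne(3,3)$ we have $|\langle U_iU_j\rangle|\le Cd$ by \eqref{V}, and $|\nabla\bar u|\le CK$. For $i=j=3$ we use $|\partial_z\bar w|\le C$. So the right-hand side of \eqref{germano} is at most $CKd+C\|f\|_\infty e^{1/2}$.

Now introduce the weight
$$
\zeta_0(x)=\frac1K\int_\R \exp(-|s|/K)\,k(x-se_3)\,ds .
$$
It satisfies
$$
|\nabla\zeta_0|+|\nabla^2\zeta_0|+K|\partial_z\zeta_0|+k*\zeta_0\le C\zeta_0,
$$
where the last bound follows from $k*k\le Ck$. Moreover $\zeta_0\ge c/K$ on $D_1\times(-K,K)$, and $\int\ell^2\zeta_0\le C$ for $\ell(x)=\log(2+|x'|+|z|/K)$.

Let $\zeta=\zeta_0(x-\xi(t))$, $E=\int e\zeta$ and $\mathcal D=\int d^2\zeta$, and integrate \eqref{germano} against $\zeta$. The dissipation is at least $c\mathcal D-CK^2$. By Lemma~\ref{hedberg}, the vertical transport term satisfies
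$$
|e(\bar w-\dot h)\partial_z\zeta|\le CKd\,\big(L+\ell(x-\xi)\big)\zeta .
$$
Apart from the force, all the remaining terms are at most $CK^{1/2}d^{3/2}\zeta$. Young's inequality gives
\begin{equation}\label{ode}
\dot E+c\mathcal D\le CL^2K^2+C\|f\|_\infty E^{1/2},\qquad E^2\le CK^2\mathcal D .
\end{equation}
Thus $y=(1+E/K^2)\exp(-C\int_{-2}^t\|f\|_\infty)$ satisfies $\dot y+cy^2\le CL^2$. Whatever its initial value, $y\le CL$ for $t\ge-1$. Integrating \eqref{ode}, we get $\int_{-1}^0\mathcal D\le CL^2K^2$. The lemma follows from these two bounds, from \eqref{U}, and from $|u(y)-\bar u(y)|\le|U(x,y)|+CK$ for $|x-y|\le1$.
\end{proof}

We can always let $\xi$ move with the velocity $S_1w$ and end at a prescribed point. Under the assumptions of the lemma we therefore have, on {\it every} translate $\Pi$ of $D_1\times(-K,K)$,
\begin{equation}\label{bmo}
\fint_\Pi|u-S_1u|^2+\inf_{b\in\R}\fint_\Pi|w-b|^2\le CK^2\qquad\text{at }t=0 .
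\end{equation}
For the second term we have used Lemma~\ref{hedberg}.

\begin{Proposition}\label{key}
There is $K_0=K_0(A)\ge A$ with the following property. Let $K\ge K_0$, and let $u$ be a solution on $[-K_0,0]$ with $\|v(t)\|_M\le A$ and $\|f\|_{L^1L^\infty}\le1/K_0$. Assume that one of the following holds for all $\rho$ and $t$:
\begin{enumerate}
\item[\rm(i)] $\osc_\rho w\le K/\rho$;
\item[\rm(ii)] $\osc_\rho w\le K\max(1,1/\rho)$ and $|v|\le A/r$.
\end{enumerate}
Then $\osc_1w(\cdot,0)\le K/4$.
\end{Proposition}

\begin{proof}
Suppose that $u_n,K_n$ is a counterexample with $K_0=n$. We pass to subsequences without comment, and we may assume that the same alternative holds for all $n$. Both alternatives imply \eqref{hyp}. After a translation, which in case (ii) moves the axis, there are admissible test functions $\vf^n$ with
\begin{equation}\label{nontriv}
|\vf^n*w_n(0,0)|>K_n/4 .
\end{equation}

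{\it Step 1: re-scaling.} Define $h_n$ by $h_n(0)=0$ and
$$
\dot h_n(t)=\int S_1w_n(x',K_nz+h_n(t),t)\,\eta(x)\,dx,
$$
and set
$$
W_n=K_n^{-1}\big(w_n(x',K_nz+h_n,t)-\dot h_n\big),\qquad V_n=v_n(x',K_nz+h_n,t).
$$
Then $\nabla'\cdot V_n+\partial_zW_n=0$. Write $\nabla_n=(\nabla',K_n^{-1}\partial_z)$. By Lemma~\ref{hedberg} we may apply Lemma~\ref{energy} with $\xi=(x_0',K_nz_0+h_n)$ and $L=C\log(2+|x_0|)$. For each unit time interval $\mathcal J\subset[1-n,0]$ this gives
\begin{multline}\label{unif}
\sup_{t\in\mathcal J}\int_{x_0+P_1}W_n^2+\int_{\mathcal J}\int_{x_0+P_1}\big(W_n^4+|\nabla_nW_n|^2+K_n^{-2}|\nabla_nV_n|^2\big)\\
\le C\log^4(2+|x_0|).
\end{multline}
In the new variables Lemma~\ref{trace} reads
\begin{equation}\label{tracen}
\int|V_n||g|\,dx\le C\int|\nabla_ng|\,dx .
\end{equation}
Hence, on bounded sets, $V_n$ is bounded in $L^\infty_tL^1_x$, and $V_nW_n$, $W_n^2$ and $K_n^{-1}|V_n|^2$ are bounded in $L^2_tL^1_x$. Eliminating the pressure between the horizontal and the vertical momentum equations, we find
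\begin{equation}\label{curl}
\nabla'\big(\partial_tW_n+\nabla'\cdot(V_nW_n)+\partial_z(W_n^2)-\Delta'W_n\big)=K_n^{-2}\partial_t\partial_zV_n+\mathcal R_n .
\end{equation}
Here $\mathcal R_n$ is a finite sum of spatial derivatives of functions which tend to zero in $L^1$ on bounded sets. The term $\ddot h_n/K_n$ has been removed by $\nabla'$.

{\it Step 2: compactness.} We claim that for each $\Phi\in C_c^\infty(\R^3)$ the functions $t\mapsto\int W_n\Phi$ are equicontinuous on bounded intervals. Let $\Phi_0=S'_1\eta$. For any $R$ we can write
$$
\Phi=\Big(\int\Phi\Big)\Phi_0+\nabla'\cdot\Psi+\eta'_R(x')\,\partial_z\psi(z),
$$
with test functions $\Psi$ and $\psi$, the latter independent of $R$. By the choice of $h_n$ and \eqref{unif}, $\int W_n\Phi_0\to0$ uniformly in $t$. For the second term the claim follows from \eqref{curl}. The third term contributes $-\int\psi\,V_n\cdot\nabla'\eta'_R$, which is $O(R^{-1})$ uniformly in $n$ and $t$ by \eqref{tracen}. This proves the claim. Thus $W_n(t)\to W(t)$ weakly in $L^2_{\rm loc}$ for every $t\le0$, and $W$ is weakly continuous up to $t=0$.

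For $\rho\le1$ let $W_{n,\rho}$ be defined like $W_n$, with $S_\rho w_n$ in place of $w_n$. By \eqref{dyadic}, \eqref{slow} and Lemma~\ref{hedberg}, these functions are Lipschitz in $x$ uniformly in $n$ and $t$, and
\begin{equation}\label{Wrho}
|W_{n,\rho}|\le C\big(\rho^{-1}+\log(2+|x|)\big).
\end{equation}
They therefore converge pointwise to $S'_\rho W$. By \eqref{unif}, $W_n-W_{n,\rho}=O(\rho)$ in $L^2$ on bounded sets. So $W_n\to W$ strongly in $L^2$ on bounded sets.

Let $V$ be the limit of $V_n$ in the sense of measures. Taking for $g$ in \eqref{tracen} a product of functions of $x'$ and of $z$, we see that $V$ satisfies \eqref{slice} with a larger constant. To identify the limit of $V_nW_n$, choose a smooth $\widetilde W$ such that $W-\widetilde W$ and $\nabla'(W-\widetilde W)$ have norm at most $\ve$ in $L^2$ on the support of a cut-off $\chi$. For $g=\chi(W_n-\widetilde W)$, \eqref{tracen} gives
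$$
\Big(\iint|V_n||g|\Big)^2\le C\iint|V_n|g^2\le C\|g\|_2\|\nabla_ng\|_2\le C\ve+o(1).
$$
Hence $V_nW_n\to VW$ in distributions. We now obtain from \eqref{curl}
\begin{equation}\label{withF}
W_t+\nabla'\cdot(VW)+\partial_z(W^2)-\Delta'W=F,\qquad\nabla'\cdot V+\partial_zW=0,
\end{equation}
where $F$ is a distribution in $(z,t)$ only.

The limit $W$ is not a function of $t$ alone. Indeed, by \eqref{slow} and \eqref{nontriv}, the function $K_n^{-1}\vf^n*w_n(0,K_nz,0)$ has constant sign and modulus at least $1/8$ on a fixed interval around $z=0$. Averaging in $z$ gives $|\int W_n(x,0)\Phi_n|\ge1/8$, where the $\Phi_n$ have mean zero, have a common compact support, and converge uniformly. So $W(\cdot,0)$ is not constant, and the same holds at nearby times.

{\it Step 3: the term $F$.} Let $[g]_R=\int g\,\eta'_R\,dx'$. We restrict $(z,t)$ to a bounded set and let $R\to\infty$. By \eqref{unif} and Lemma~\ref{trace}, $[\Delta'W]_R$ and $[\nabla'\cdot(VW)]_R$ are $O(R^{-1}\log^2R)$ in $L^1$. For $\rho\le1$, \eqref{unif} gives
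$$
[W^2-(S'_\rho W)^2]_R=O(\rho\log^4R)\quad\text{in }L^1,
$$
while \eqref{Wrho} and \eqref{slice} give
$$
\big|\partial_z[(S'_\rho W)^2]_R\big|\le C(\rho^{-1}+\log R)\,\rho^{-1}R^{-1}.
$$
With $\rho=R^{-1/3}$ both quantities tend to zero. We conclude that
\begin{equation}\label{F}
\partial_t[W]_R\to F\quad\text{in distributions}.
\end{equation}
Since $|\partial_z[W]_R|\le CR^{-2}$, the distribution $F$ depends only on $t$. Testing \eqref{withF} with $\Phi_0$ and using $\int W\Phi_0=0$, we see that $F\in L^2$ on bounded intervals. For any $H(t)$ with $\ddot H=F$, the pair
$$
w=W(x',z+H(t),t)-\dot H(t),\qquad v=V(x',z+H(t),t)
$$
is then a slender flow, and $w$ is not constant.

{\it Step 4: large scales.} Fix $R\ge1$. The solution $Ru_n(Rx,R^2t)$ satisfies \eqref{hyp} with $K=\sigma RK_n$, where $\sigma=1/R$ in case (i) and $\sigma=1$ in case (ii). For large $n$ we may apply \eqref{bmo} to it at any given time. In the limit we obtain, for all $x_0$ and $t$,
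$$
\inf_{b\in\R}\fint_{D_R(x_0')\times\{|z-z_0|<\sigma R^2\}}|W-b|^2\le C\sigma^2 .
$$

In case (i), summing over dyadic $R$ shows that the means of $W$ over these cylinders converge to a limit $b(t)$ independent of $x_0$, and that the last bound holds with $b=b(t)$. Together with $|\partial_z[W]_R|\le CR^{-2}$ this gives $|[W]_R-b(t)|\le C/R$. By \eqref{F}, $\dot b=F$, so we may take $\dot H=b$. Then $w$ satisfies condition (i) of Proposition~\ref{rigid}.

In case (ii) the translated axes either converge, or escape to infinity, in which case $v=0$. After a horizontal translation we have $|v|\le A/r$, and $w$ satisfies condition (ii) of Proposition~\ref{rigid}.

In both cases $w$ must be constant, a contradiction.
\end{proof}

\section{Liouville theorems}\label{ancient}

Weak and mild solutions are understood as in \cite{KNSS}. Our first theorem assumes no symmetry.

\begin{Theorem}\label{ancienttypeone}
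Let $u=(v,w)$ be a bounded weak solution of \eqref{nse} in $\past$ with $|v|\le A/r$. Then there is a bounded function $b(t)$ such that, for all $x$, all $R$ and almost all $t$,
\begin{equation}\label{scaled}
\frac1R\int_{B_R(x)}|u(y,t)-b(t)e_3|^2\,dy\le C(A).
\end{equation}
If $u$ is mild, then $b$ is constant.
\end{Theorem}

\begin{proof}
By \cite[Lemma 3.1, Remark 3.1 and Section 4]{KNSS}, the spatial derivatives of $u$ are bounded, and \eqref{forced} holds with $f=\dot\beta(t)$ for some locally bounded $\beta$. For mild solutions $\beta=0$. Mollifying the equation, we get
\begin{equation}\label{mean}
\partial_t(S_Ru-\beta)=O(1/R)\qquad(R\to\infty).
\end{equation}
Hence $\beta$ is bounded. Since $S_Rv\to0$, its horizontal part is constant and can be taken to be zero. Replacing $u$ by $u(x+\int_0^t\beta,t)-\beta(t)$, we may thus assume that $f=0$. We also enlarge $A$ so that $\|v\|_M\le A$.

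The function $N(\rho)=\sup_t\osc_\rho w(\cdot,t)$ is bounded. We claim that $\rho N(\rho)\le K_0$ for all $\rho$. Suppose instead that $R_0N(R_0)>K_0$. Choose $R$ at which $N(\rho)\min(\rho,R_0)$ is at least half of its supremum. Then $K=2RN(R)>K_0$ and
$$
N(\rho)\le2N(R)\max(1,R/\rho)\quad\text{for all }\rho .
$$
So all backward time translates of $Ru(Rx,R^2t)$ satisfy condition (ii) of Proposition~\ref{key}. It follows that $K/2=RN(R)\le K/4$, which is absurd.

By the claim and \eqref{dyadic}, $S_Rw$ converges to a function $b(t)$ as $R\to\infty$, and $|S_Ru-be_3|\le C/R$. By \eqref{mean}, $b$ is constant in the present frame. Finally, \eqref{bmo} applied to $Ru(Rx,R^2t)$ with $K=K_0$ gives $\int_{B_R(x)}|u-S_Ru|^2\le CR$. This proves \eqref{scaled}.
\end{proof}

In the axi-symmetric case, \eqref{scaled} brings us within the range of the following theorem of Lei and Zhang \cite{LZ}: {\it a bounded ancient axi-symmetric weak solution vanishes if $ru_\theta$ is bounded and $u_re_r+u_ze_z$ is the curl of a field in $L^\infty_tBMO_x$.}

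\begin{Theorem}\label{liouville}
Let $u$ be a bounded axi-symmetric weak solution of \eqref{nse} in $\past$ such that, for some constant $C$,
$$
|u_r|+|u_\theta|\le\frac Cr .
$$
Then $u=(0,0,b(t))$. If $u$ is mild, then it is constant.
\end{Theorem}

\begin{proof}
Let $b$ be given by Theorem~\ref{ancienttypeone}, and put $\tilde u=u(x+e_3\int_0^tb,t)-b(t)e_3$. This is a bounded ancient axi-symmetric solution with bounded $r\tilde u_\theta$. By \eqref{scaled}, $\sup_t\|\tilde u\|_M<\infty$. Potentials of order one map functions of finite norm \eqref{morrey} into $BMO$, see \cite{Adams}. The Biot-Savart potential of $\tilde u_re_r+\tilde u_ze_z$ therefore lies in $L^\infty_tBMO_x$, and the theorem just quoted gives $\tilde u=0$.
\end{proof}

\begin{Remark}
Under \eqref{knss} we must have $b=0$, so Theorem 5.3 of \cite{KNSS} is a special case. Some restriction on the growth of $u_z$ is necessary, as the Poiseuille flow $u=r^2e_3$ shows.
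\end{Remark}

\section{Singularities and the horizontal velocity}\label{sing}

Let $\mathcal Q=B_1\times(-1,0)$. A {\it suitable weak solution} in $\mathcal Q$ is a distributional solution $(u,p)$ of \eqref{nse} with $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $p\in L^{3/2}(\mathcal Q)$ which satisfies the local energy inequality. A point $(x,t)$ with $t\le0$ is {\it regular} if $u$ is bounded in some parabolic ball $B_R(x)\times(t-R^2,t)$. The singular points form a relatively closed set of zero one-dimensional parabolic Hausdorff measure \cite{CKN,LS}. When we use the norm \eqref{morrey}, functions on $B_1$ are extended by zero.

\begin{Theorem}\label{typeone}
Let $u=(v,w)$ be a suitable weak solution in $\mathcal Q$ which is bounded in $B_1\times(-1,t')$ for each $t'<0$. Assume that $\esssup_t\|v(t)\|_M<\infty$. Then there are $R_0>0$ and $B<\infty$ such that
\begin{equation}\label{typeI}
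\frac1R\int_{B_R(x)}|u(y,t)|^2\,dy\le B\qquad\text{whenever }B_R(x)\subset B_{R_0},\ -R_0^2<t<0 .
\end{equation}
\end{Theorem}

\begin{proof}
We begin with a standard localization. By partial regularity there is a spherical shell around the origin in which $u$ is bounded up to $t=0$. In a smaller shell, and for $-\frac12\le t<0$, all spatial derivatives of $u$ are bounded. There $p$, $u_t$ and their spatial derivatives belong to $L^{3/2}_tL^\infty_x$.

Let $\chi\in C_c^\infty(B_1)$ equal one near the origin, with $\nabla\chi$ supported in the smaller shell. Let $\tilde u=\chi u-\mathcal B(u\cdot\nabla\chi)$, where $\mathcal B$ is Bogovskii's right inverse of the divergence in that shell. Then $\tilde u$ solves the Navier-Stokes equations with a force supported in the shell, all of whose spatial derivatives are in $L^{3/2}_tL^\infty_x$. After applying the Helmholtz projection to the force, we see that $\tilde u$ is a solution on $[-\frac12,0)$ in the sense of Section~\ref{large}. It has bounded energy, it equals $u$ near the origin, and $\|\tilde v\|_M\le A$ for some $A$. We drop the tildes.

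Define
$$
K(t)=\sup_{-1/2\le s\le t}\ \sup_{\rho>0}\ \rho\osc_\rho w(\cdot,s).
$$
This is finite for $t<0$, because
\begin{equation}\label{trivial}
\rho\osc_\rho w\le C\min\big(\rho\|u\|_\infty,\ \rho^{-1/2}\|u\|_2\big).
\end{equation}
Suppose that $K_n=K(t_n)\to\infty$. Choose $s_n\le t_n$ and $\rho_n$ with $\rho_n\osc_{\rho_n}w(\cdot,s_n)\ge K_n/2$. By \eqref{trivial}, $\rho_n\to0$ and $s_n\to0$. The solutions $\rho_nu(\rho_nx,s_n+\rho_n^2t)$ are defined on time intervals which exhaust $(-\infty,0]$, and their forces have norm $O(\rho_n)$ in $L^1L^\infty$. They satisfy condition (i) of Proposition~\ref{key} with $K=K_n$, but not its conclusion. This is impossible for large $n$.

Hence $K(t)\le K$ for some $K\ge A$. Since $S_Ru\to0$ as $R\to\infty$, \eqref{dyadic} gives $|S_Ru|\le CK/R$. For small $R$, the re-scaled form of \eqref{bmo} gives $\int_{B_R(x)}|u-S_Ru|^2\le CK^3R$. Together these prove \eqref{typeI}.
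\end{proof}

For the purpose of excluding singularities, boundedness before the final time is no restriction. Suppose that the origin is singular. By partial regularity we can find a cylinder $B_{R_1}\times(t_1,0)$ with no singular points on its parabolic boundary. We then take an earliest singular point in this cylinder and re-scale a small parabolic ball around it to $\mathcal Q$. For an axi-symmetric solution this point lies on the axis. We make this reduction in both of the following proofs.

Seregin \cite{Ser20} proved that {\it if the origin is a singular point of an axi-symmetric suitable weak solution in $\mathcal Q$, then}
\begin{equation}\label{ser}
\limsup_{R\to0}\ \esssup_{-R^2<t<0}\frac1R\int_{B_R}|u|^2=\infty .
\end{equation}

\begin{Theorem}\label{radial}
Let $u$ be an axi-symmetric suitable weak solution in $\mathcal Q$ with
$$
\esssup_{-1<t<0}\|u_r(t)\|_M<\infty .
$$
Then the origin is a regular point. In particular, this is so if $|u_r|\le C/r$ for some $C$, or if $u_r\in L^\infty_tL^{3,\infty}_x$.
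\end{Theorem}

\begin{proof}
Suppose that the origin is singular, and make the reduction above. Take a ball around the origin on whose boundary $u$ is bounded up to $t=0$. The function $\Gamma=ru_\theta$ vanishes on the axis and satisfies
$$
\Gamma_t+u\cdot\nabla\Gamma+\frac2r\,\partial_r\Gamma=\Delta\Gamma .
$$
By the maximum principle, $\Gamma$ is bounded in this ball for $-\frac12<t<0$. Since $\|1/r\|_M<\infty$, the horizontal velocity $v=u_re_r+u_\theta e_\theta$ satisfies the hypothesis of Theorem~\ref{typeone} in a smaller cylinder. Now \eqref{typeI} contradicts \eqref{ser}.
\end{proof}

Our last application concerns general solutions. We need two known facts about suitable weak solutions, both of which can be found in \cite[Section 2]{AB}.

(a) The bound \eqref{typeI} implies that
$$
\frac1R\iint|\nabla u|^2\quad\text{and}\quad\frac1{R^2}\iint\Big(|u|^3+\Big|p-\fint_{B_R(x)}p\Big|^{3/2}\Big)
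$$
are bounded uniformly over all parabolic balls, of any radius $R$, in a smaller neighborhood of the origin.

(b) A sequence with uniform bounds of this kind has a subsequence which converges to a suitable weak solution, in $L^3$ on bounded sets. If the subsequence is not uniformly bounded in any parabolic ball at the origin, then the origin is singular for the limit.

By the equation, the convergence in (b) also holds weakly in $L^2_{\rm loc}$ at each time, including the final one.

\begin{Theorem}\label{ess}
Let $u=(v,w)$ be a suitable weak solution in $\mathcal Q$, not necessarily axi-symmetric. If $v\in L^\infty(-1,0;L^3(B_1))$, then the origin is a regular point.
\end{Theorem}

\begin{proof}
Suppose not. After the reduction above, Theorem~\ref{typeone} applies. By (a) and (b), the solutions $\lambda u(\lambda x,\lambda^2t)$ converge, along a sequence $\lambda\to0$, to a solution $U=(V,W)$ in $\past$. It is singular at the origin, it satisfies \eqref{typeI} and the bounds in (a) on all balls, and $V\in L^\infty_tL^3_x$.

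Since $v(\cdot,0)\in L^3$, we have $V(\cdot,0)=0$. Hence $W(\cdot,0)$ does not depend on $z$, and by \eqref{typeI} it belongs to $L^2(\R^2)$. Consequently $\lambda W(\lambda x',0)\to0$ in $L^2_{\rm loc}$ as $\lambda\to0$. Magnifying a second time, we may assume that $U(\cdot,0)=0$.

We claim that $U$ is bounded in $\{|x|>R\}\times(-2,0)$ for some $R$. Otherwise, by (b), translates of $U$ by suitable points $(x_n,t_n)$, with $|x_n|\to\infty$ and $-2\le t_n\le0$, converge to a singular solution. Its horizontal part vanishes, because $V\in L^\infty_tL^3_x$. Its third component is then a function of $(x',t)$ which lies in $L^\infty(-\infty,0;L^2(\R^2))$. By the vorticity equation, the gradient of this function solves the heat equation. Such a function is zero, so the limit is not singular. This proves the claim.

We finish as in \cite{ESS}. For $|x|>2R$ and $-1<t<0$, the field $U$ and its spatial derivatives are bounded. There the vorticity $\omega$ satisfies $|\omega_t-\Delta\omega|\le C(|\omega|+|\nabla\omega|)$ and $\omega(\cdot,0)=0$. By the backward uniqueness theorem of \cite{ESS}, a bounded function with these properties vanishes in this exterior region.

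By partial regularity, almost every $t\in(-1,0)$ has a neighborhood on which $U$ is bounded in all of $\R^3$. At such times, unique continuation across spatial boundaries \cite{ESS} gives $\omega(\cdot,t)=0$ everywhere. So $U(\cdot,t)$ is harmonic, and it vanishes by \eqref{typeI}. This contradicts the singularity of $U$ at the origin.
\end{proof}

\end{document}
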